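\documentclass[journal,draftcls,onecolumn,12pt,twoside]{IEEEtran}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\gf}{{\mathrm{GF}}}
\newcommand{\PG}{{\mathrm{PG}}}
\newcommand{\dv}{{\mathrm{div}}}
\newcommand{\C}{{\mathcal{C}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\bc}{{\mathbf{c}}}
\newcommand{\bone}{{\mathbf{1}}}

\begin{document}
\title{Plane curves, arcs and codes over finite fields of nonsquare order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When $q$ is a square, the Hermitian curve places a barrier at $\sqrt q$ in several classical problems about $\PG(2,q)$. This paper shows that for every nonsquare $q$ the barrier moves up to $q^{2/3}$. An absolutely irreducible plane curve of degree $d$ over $\gf(q)$ is proved to have $O(q+d^{16/13}q^{11/13})$ rational points, which is $o(dq)$ for $1\ll d\ll q^{2/3}$. It follows that every arc with at least $q+2-cq^{2/3}$ points lies in a conic or a hyperoval, where $c>0$ is an absolute constant. It also follows that, for nonprime $q$, every codeword of weight at most $cq^{5/3}$ in the code of the plane is a combination of few lines. The thresholds for curves and for codewords have the best possible exponents when $q$ is a cube. The proofs rest on the minimum distance of a code whose exponents are restricted digit by digit.
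\end{abstract}

\section{Introduction}

Let $q=p^h$ with $p$ prime, and let $\PG(2,q)$ be the projective plane over $\gf(q)$. A \emph{$k$-arc} is a set of $k$ points of $\PG(2,q)$ with no three on a line. Equivalently, its points are the columns of a generator matrix of a $[k,3,k-2]$ MDS code. An arc is \emph{complete} if no larger arc contains it. The largest arcs are the conics, with $q+1$ points, when $q$ is odd, and the \emph{hyperovals}, with $q+2$ points, when $q$ is even. The size of the second largest complete arc is denoted by $m'(2,q)$. The \emph{code of the plane}, denoted by $\C(q)$, is the linear code over $\gf(p)$ spanned by the incidence vectors $\bone_\ell$ of the lines $\ell$.

The following three problems are governed by the same square root. In each case we quote the best general bounds known to us.
\begin{itemize}
\item \emph{Curves.} An absolutely irreducible plane curve of degree $d\ge2$ has at most about $dq$ rational points \cite{HK10}. The Hasse--Weil bound improves on this only for $d\lesssim\sqrt q$. The method of St\"ohr and Voloch \cite{SV86} goes much further over prime fields, but in small characteristic it is obstructed by the Frobenius nonclassical curves \cite{HV90}.
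\item \emph{Arcs.} The problem of determining $m'(2,q)$ goes back to Segre \cite{Segre67}; see \cite{BL19} for a survey. For even squares $q>4$ one has $m'(2,q)=q-\sqrt q+1$ \cite{Segre67,FHT86}. For odd $h\ge3$, Voloch \cite{Voloch91} proved
$$
m'(2,q)\le q-\sqrt{2q}+2 \ \ (p=2),\qquad
m'(2,q)\le q-\tfrac14\sqrt{pq}+\tfrac{29}{16}p+1 \ \ (p>2).
$$
For prime $q$ he obtained a deficiency linear in $q$ \cite{Voloch90}.
\item \emph{Codewords.} For $h>2$ and $q>27$, Sz\H{o}nyi and Weiner \cite{SW18} proved that a codeword of $\C(q)$ of weight $w<(\lfloor\sqrt q\rfloor+1)(q+1-\lfloor\sqrt q\rfloor)$ is a combination of $\lceil w/(q+1)\rceil$ lines.
\end{itemize}
For square $q$ these exponents cannot be improved, and the Hermitian curve is the reason. For nonsquare $q$ there is no Hermitian curve, yet in any fixed characteristic the bounds above keep the same exponents. The question studied here is whether the square root is the true order of magnitude for nonsquare $q$.

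We show that it is not, in all three problems. Theorems \ref{thm-curves}, \ref{thm-arcs} and \ref{thm-code} replace $q^{1/2}$ by $q^{2/3}$, uniformly in $p$. For curves and codewords this determines the threshold up to a constant factor whenever $q$ is a cube. For arcs it gives a larger exponent for every odd $h\ge5$, but it does not determine $m'(2,q)$.

The starting point is an idea of Tang, Wang and Ding \cite{TWD21}. They describe a subfield subcode of an MDS code by a set of exponents in which each base-$4$ digit is restricted separately. A codeword of very large degree then becomes a polynomial of small degree in the conjugates of the variable, and substitutions can be computed one digit at a time. We use codes of this kind with two digits, and a substitution which exchanges the digits. It shows that for nonsquare $q$ a codeword has very few zeros. A curve with too many points carries functions which restrict to this code on a line, and so many functions are incompatible with its genus.

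\section{Plane curves and linear series over finite fields}\label{sec-prelim}

Let $\cX$ be an absolutely irreducible plane curve of degree $d\ge2$ over $\gf(q)$. Let $F=\gf(q)(x,y)$ be its function field, $g$ its genus, and $N$ the number of its nonsingular points in $\PG(2,q)$. The curve has at most $d^2/2$ singular points, and
\begin{equation}\label{eqn-basic}
g\le d^2/2,\qquad N\le d(q+1),\qquad N\le q+1+2g\sqrt q .
\end{equation}
The last inequality is the Hasse--Weil bound \cite{HKT08}.

For a divisor $G$ of $F$, write $\cL(G)$ for its Riemann--Roch space. Let $L$ be the divisor of degree $d$ cut out by the line at infinity. For $1\le u<d$, the monomials $x^iy^j$ with $i+j\le u$ are linearly independent elements of $\cL(uL)$. They define a base-point-free linear series of dimension $u(u+3)/2$.

After exchanging $x$ and $y$ if necessary, $x$ is a separating variable. Then for every power $\nu$ of $p$, the elements $1,x,\ldots,x^{\nu-1}$ form a basis of $F$ over the subfield $F^\nu$ of $\nu$-th powers. The Hasse derivatives with respect to $x$ define a ring homomorphism
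$$
\tau:F\to F[[T]],\qquad \tau(f)=\sum_{k\ge0}D^{(k)}f\cdot T^k,\qquad \tau(x)=x+T .
$$
Let $f_0,\ldots,f_M\in F$ be linearly independent over $\gf(q)$. An integer $k\ge0$ is an \emph{order} of these functions if the row $(D^{(k)}f_0,\ldots,D^{(k)}f_M)$ is not an $F$-linear combination of the rows with smaller $k$. There are exactly $M+1$ orders. They are the values taken by $\mathrm{ord}_T\sum_jc_j\tau(f_j)$ on the nonzero vectors $(c_j)\in F^{M+1}$.

We need the following results of St\"ohr and Voloch.

\begin{theorem}\cite{SV86}\label{thm-SV}
Let $f_0,\ldots,f_M\in\cL(G)$ be linearly independent over $\gf(q)$, with $M\ge1$ and orders $\varepsilon_0<\cdots<\varepsilon_M$.
\begin{enumerate}
\item[(a)] $\varepsilon_M\le\deg G$.
\item[(b)] If $\varepsilon$ is an order and $\binom{\varepsilon}{k}\not\equiv0\pmod p$, then $k$ is an order.
\item[(c)] The Wronskian $\det(D^{(\varepsilon_i)}f_j)$ belongs to $\cL\big((M+1)G+(\sum_i\varepsilon_i)\,\dv(dx)\big)$.
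\item[(d)] If the series is base-point-free and $g\ge1$, then $N\le 2g\varepsilon_M+(q/M+1)\deg G$.
\end{enumerate}
\end{theorem}

Part (d) is \cite[Theorem 2.13]{SV86} with each Frobenius order bounded by $\varepsilon_M$.

We also need a weak form of Castelnuovo's genus bound, which is valid in every characteristic \cite{Rathmann87}. The hypothesis below makes the complete linear series of $G$ birational.

\begin{theorem}\label{thm-Cast}
If $1,x,y\in\cL(G)$, then
$$
g\le\frac{(\deg G)^2}{2(\dim\cL(G)-2)} .
$$
\end{theorem}

These two theorems have been used together before in the study of maximal curves \cite{FT96}.

\section{A family of two-digit codes over $\gf(q)$}\label{sec-twisted}

Let $\nu$ be a power of $p$ with $1\le\nu\le q$, and let $a,b\ge0$ be integers. Define
$$
\cT_\nu(a,b)=\left\{\big(H(w,w^\nu)\big)_{w\in\gf(q)}: H\in\gf(q)[W,Y],\ \deg_WH\le a,\ \deg_YH\le b\right\}.
$$
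The exponents that occur are $i+j\nu$ with $0\le i\le a$ and $0\le j\le b$. Such codes are known as twisted tensor product codes \cite{Betten08,CD13}. Bounding the degree shows that a nonzero codeword has at most $a+b\nu$ zeros. For nonsquare $q$ much more is true. Put
$$
\Theta_\nu(a,b)=
\begin{cases}
a^2+b^2\nu^2/q & \mbox{if } \nu^2>q,\\
a^2q/\nu^2+b^2 & \mbox{if } \nu^2<q.
\end{cases}
$$

For $p=2$ and $\nu^2=2q$, a bound of the following type appears in the work of Breuillard, Green and Tao on Suzuki groups \cite{BGT11}. Baek and Kim \cite{BK26} recently used a similar intersection of two curves for a family of $[q+1,6]$ codes.

\begin{lemma}\label{lem-twisted}
Let $q$ be a nonsquare, and let $H\in\gf(q)[W,Y]$ be nonzero with $\deg_WH\le a$ and $\deg_YH\le b$. Then $H(w,w^\nu)=0$ for at most $\Theta_\nu(a,b)$ elements $w\in\gf(q)$.
\end{lemma}

\begin{proof}
If $y=w^\nu$, then $w=y^{q/\nu}$. Exchanging the two variables therefore reduces the proof to the case $\nu^2>q$. Then $\rho=\nu^2/q$ is an odd power of $p$.

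Let $\phi$ be the ring endomorphism of $\gf(q)[W,Y]$ given by
$$
c\mapsto c^\nu\ \ (c\in\gf(q)),\qquad W\mapsto Y,\qquad Y\mapsto W^\rho .
$$
Since $w^{\nu^2}=w^\rho$ on $\gf(q)$, we have
\begin{equation}\label{eqn-phi}
\phi(H)(w,w^\nu)=H(w,w^\nu)^\nu\quad(w\in\gf(q)),\qquad \phi(\phi(H))=H^\rho .
\end{equation}

Suppose first that $H$ is irreducible, with bidegree exactly $(a,b)\ne(0,0)$. Then $\phi(H)$ has bidegree $(\rho b,a)$. If $H$ divides $\phi(H)$, then $\phi(H)$ divides $H^\rho$ by (\ref{eqn-phi}), so $\phi(H)$ is a constant multiple of some $H^k$. Comparing degrees gives $\rho b=ka$ and $a=kb$. Hence $\rho=k^2$, which is impossible.

Thus $H$ and $\phi(H)$ are coprime. By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, they have at most $a^2+\rho b^2$ common zeros. By (\ref{eqn-phi}), every zero $(w,w^\nu)$ of $H$ is one of these.

For general $H$, add this bound over the irreducible factors. If these have bidegrees $(a_i,b_i)$, then $\sum a_i^2\le a^2$ and $\sum b_i^2\le b^2$.
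\end{proof}

\begin{example}
Let $q=2^h$ with $h$ odd, let $\nu=\sqrt{2q}$, and let $3a^2<q$. Then $\cT_\nu(a,a)$ has dimension $(a+1)^2$ and minimum distance at least $q-3a^2$. In contrast, if $q$ is a square and $\nu=\sqrt q$, then $Y-W$ already has $\sqrt q$ zeros. The $[17,4,12]$ code of \cite{TWD21}, whose words vanish at up to five points, is a projective instance of the square case with $a=b=1$.
\end{example}

This lemma is the only place where the hypothesis that $q$ is a nonsquare is used.

\section{The number of rational points of a plane curve}\label{sec-curves}

We keep the notation of Section \ref{sec-prelim}. The first lemma turns a large order into a relation whose coefficients are $\nu$-th powers of functions of small degree. The connection between orders and such relations is due to Garcia and Voloch \cite{GV87}.

\begin{lemma}\label{lem-relation}
Let $g\ge d$ and $1\le u<d$. Let $\varepsilon$ be the largest order of the monomials $x^iy^j$ with $i+j\le u$, and assume that $\varepsilon>2u^2$. Then there are an integer $m$ with $1\le m\le u$, a power $\nu$ of $p$, and an effective divisor $E$ with
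\begin{equation}\label{eqn-nu}
2m^2<\frac{m\varepsilon}{u}\le\nu\le md,\qquad \nu\deg E\le6m^4g,
\end{equation}
together with functions $z_{ij}\in\cL(E)$, not all zero, such that
\begin{equation}\label{eqn-relation}
\sum_{i+j\le m}z_{ij}^{\nu}\,x^iy^j=0 .
\end{equation}
\end{lemma}

\begin{proof}
For $Z\in F[X,Y]$, put $v(Z)=\mathrm{ord}_T\,Z(\tau(x),\tau(y))$. Some $Z$ of degree at most $u$ has $v(Z)=\varepsilon$. Both $v$ and the degree are additive on products. Passing to a factor, we obtain an irreducible $Z$ of some degree $m\le u$ with
$$
\nu:=v(Z)\ge m\varepsilon/u>2m^2 .
$$

\subsubsection*{The orders in degree $m$}
Let $Z'$ have degree at most $m$ and not be a multiple of $Z$. Put $k=\min\{v(Z),v(Z')\}$. The substitution $X\mapsto\tau(x)$, $Y\mapsto\tau(y)$ maps $F[X,Y]/(Z,Z')$ onto $F[T]/(T^k)$, because $X-x$ goes to $T$. B\'ezout's theorem gives $k\le m^2$. Hence $v(Z')\le m^2$.

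Let $f_0,\ldots,f_M$ be the monomials in $x,y$ of degree at most $m$, so that $M=m(m+3)/2\le2m^2$. We have shown that their orders satisfy
$$
\varepsilon_0<\cdots<\varepsilon_{M-1}\le m^2<\nu/2,\qquad \varepsilon_M=\nu .
$$
Theorem \ref{thm-SV}(a) gives $\nu\le md$. Let $p^e$ be the largest power of $p$ dividing $\nu$. By Lucas' theorem and Theorem \ref{thm-SV}(b), $\nu-p^e$ is an order. If $\nu\ne p^e$, this order lies in $[\nu/2,\nu)$, which is impossible. So $\nu$ is a power of $p$.

\subsubsection*{The coefficients of $Z$}
Write $f_j=\sum_{i<\nu}c_{ji}x^i$ with $c_{ji}\in F^\nu$. Since $\tau(c)\equiv c\pmod{T^\nu}$ for $c\in F^\nu$, we have
$$
\tau(f_j)\equiv\sum_{i<\nu}c_{ji}(x+T)^i\pmod{T^\nu}.
$$
The powers $(x+T)^i$ with $i<\nu$ form a basis of $F[T]/(T^\nu)$. As $v(Z)\ge\nu$, the rows of the matrix $(c_{ji})$ are dependent over $F$, and hence over $F^\nu$.

This gives a nonzero $Z_1\in F^\nu[X,Y]$ of degree at most $m$ with $Z_1(x,y)=0$ and $v(Z_1)\ge\nu$. By the previous step, $Z_1$ is a scalar multiple of $Z$. Scale $Z_1$ so that one coefficient equals $1$, and write its coefficients as $z_{ij}^\nu$. Then (\ref{eqn-relation}) holds. Let $E$ be the least divisor with all $z_{ij}\in\cL(E)$. It is effective, since some $z_{ij}$ equals $1$.

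\subsubsection*{The degree of $E$}
The matrix $(D^{(\varepsilon_i)}f_j)$ with $0\le i<M$ and $0\le j\le M$ has rank $M$ and annihilates the coefficient vector of $Z$. Hence its maximal minors are, up to sign, the functions $f z_{ij}^\nu$ for a single $f\in F^*$.

If a minor is nonzero, then $\varepsilon_0,\ldots,\varepsilon_{M-1}$ are the orders of the $M$ monomials occurring in it. By Theorem \ref{thm-SV}(c), all the minors therefore lie in $\cL(G)$, where
$$
G=MmL+(\varepsilon_0+\cdots+\varepsilon_{M-1})\,\dv(dx).
$$
It follows that $\dv(f)-\nu E+G\ge0$. Taking degrees and using $d\le g$, we get
$$
\nu\deg E\le Mmd+Mm^2(2g-2)\le2m^3d+4m^4g\le6m^4g .
$$
\end{proof}

The second lemma finds the code $\cT_\nu(a,b)$ on a vertical line and deduces that the genus is small.

\begin{lemma}\label{lem-genus}
Let $q$ be a nonsquare. Under the hypotheses of Lemma \ref{lem-relation}, let $m,\nu,E$ be as given there, and assume that $\nu\le q$. Let $a,b$ be positive integers with
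$$
ab\ge2m,\qquad a\deg E\le bd,\qquad N-14m^4g>q\,\Theta_\nu(a,b).
$$
Then $g\le 9md^2/(2a)$.
\end{lemma}

\begin{proof}
Let $k$ be the largest $j$ such that some $z_{ij}$ is nonzero, and put $A=\sum_iz_{ik}^\nu x^i$. Since $m<\nu$, the powers $1,x,\ldots,x^m$ are independent over $F^\nu$. Hence $A\ne0$, and (\ref{eqn-relation}) forces $k\ge1$. Note that $A\in\cL(\nu E+mL)$.

From the $N$ nonsingular rational points, discard those in the supports of $L$ and $E$, and the zeros of $A$. By (\ref{eqn-nu}), the number discarded is at most
$$
d+\deg E+\nu\deg E+md\le14m^4g .
$$
The remaining points lie on the $q$ lines $x=c$. So for some $c\in\gf(q)$, the set $U$ of remaining points with $x=c$ has more than $\Theta_\nu(a,b)$ elements.

For $P\in U$, define $w(P)\in\gf(q)$ by $w(P)^\nu=y(P)$. These values are distinct. By Lemma \ref{lem-twisted}, the functions
\begin{equation}\label{eqn-indep}
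w^ty^i\qquad(0\le t\le a,\ 0\le i\le b)
\end{equation}
are linearly independent on $U$.

We next compare them with functions on the curve. Put $s_j=\sum_ic^{i/\nu}z_{ij}\in\cL(E)$, where $c^{1/\nu}$ is taken in $\gf(q)$. Evaluating (\ref{eqn-relation}) on $U$ and taking $\nu$-th roots gives
\begin{equation}\label{eqn-root}
s_kw^k+s_{k-1}w^{k-1}+\cdots+s_0=0\quad\mbox{on }U .
\end{equation}
Here $s_k$ has no zero on $U$, because $s_k^\nu=A$ on $U$. Induction on $t$ using (\ref{eqn-root}) shows that
$$
(s_kw)^t\in\sum_{j<k}w^j\,\cL(tE)|_U .
$$
Hence $s_k^a$ times each function in (\ref{eqn-indep}) lies in $\sum_{j<k}w^j\,\cL(aE+bL)|_U$. Writing $R=\dim\cL(aE+bL)|_U$, we conclude that
$$
R\ge ab/k\ge ab/m\ge2 .
$$

Choose $e_1,\ldots,e_R\in\cL(aE+bL)$ whose restrictions to $U$ are independent. The functions $(x-c)^ie_j$, with $0\le i\le b$ and $1\le j\le R$, lie in $\cL(aE+2bL)$. They are linearly independent: given a dependence, divide by the lowest power of $x-c$ that occurs and restrict to $U$. Therefore
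$$
\dim\cL(aE+2bL)-2\ge(b+1)R-2\ge ab^2/m .
$$
The space $\cL(aE+2bL)$ contains $1,x,y$, and $\deg(aE+2bL)\le3bd$. Theorem \ref{thm-Cast} now gives the stated bound.
\end{proof}

We can now prove the first of the three main theorems.

\begin{theorem}\label{thm-curves}
Let $q$ be a nonsquare. An absolutely irreducible plane curve of degree $d\ge2$ over $\gf(q)$ has at most
$$
\max\left\{10q,\ 16\,d^{16/13}q^{11/13}\right\}
$$
nonsingular rational points.
\end{theorem}

\begin{proof}
Suppose that $N$ exceeds both terms, and put $u=\lceil8dq/N\rceil$. Since $N\le2dq$, we have $u\le10dq/N$. Together with $(10/16)^{13}<1/400$, this gives
\begin{equation}\label{eqn-u}
N\ge\frac{8dq}{u},\qquad u<d,\qquad u^{13}d^3<\frac{q^2}{400}.
\end{equation}
As $q+1<N/2$, the Hasse--Weil bound yields
\begin{equation}\label{eqn-g}
g>\frac{N}{4\sqrt q}\ge\frac{2d\sqrt q}{u}.
\end{equation}
Since $g\le d^2/2$, it follows that $u^2d^2>q$. Dividing the last inequality of (\ref{eqn-u}) by this one gives
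\begin{equation}\label{eqn-u11}
u^{11}d<\frac{q}{400}.
\end{equation}
In particular $u<\sqrt q$, so $g\ge d$ by (\ref{eqn-g}).

\subsubsection*{A large order}
Let $\varepsilon$ be the largest order of the monomials of degree at most $u$. Theorem \ref{thm-SV}(d), with $M=u(u+3)/2$ and $G=uL$, gives
$$
N\le2g\varepsilon+\frac{2dq}{u+3}+ud .
$$
Each of the last two terms is at most $2dq/u\le N/4$. Hence
$$
\varepsilon\ge\frac{N}{4g}\ge\frac{2dq}{ug}\ge\frac{4q}{ud}>2u^2,
$$
where the last step uses (\ref{eqn-u11}). Lemma \ref{lem-relation} applies and provides $m$, $\nu$ and $E$ with
\begin{equation}\label{eqn-nulow}
\frac{2mdq}{u^2g}\le\nu\le md<q .
\end{equation}

\subsubsection*{The choice of the code}
Put
$$
a=\left\lceil\frac{5md^2}{g}\right\rceil,\qquad b=\left\lceil\frac{36m^5d}{\nu}\right\rceil .
$$
Since $g\le d^2/2$ and $\nu\le md$, we have
$$
10m\le a\le\frac{6md^2}{g},\qquad b\le\frac{37m^5d}{\nu}.
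$$
So $ab\ge2m$, and (\ref{eqn-nu}) gives $a\deg E\le36m^5d^2/\nu\le bd$.

From (\ref{eqn-g}), (\ref{eqn-nulow}), $m\le u$ and $g\le d^2/2$, we obtain
$$
a\le\frac{3u^2d}{\sqrt q},\qquad
\frac{a\sqrt q}{\nu}\le\frac{3u^2d}{\sqrt q},\qquad
\frac{b\nu}{\sqrt q}\le\frac{37u^5d}{\sqrt q},\qquad
b\le\frac{10u^6d^2}{q}.
$$
The sum of the squares of the four left-hand sides is at least $\Theta_\nu(a,b)$. By (\ref{eqn-u}) and (\ref{eqn-u11}),
$$
\Theta_\nu(a,b)\le\frac du\left(\frac{1387\,u^{11}d}{q}+\frac{100\,u^{13}d^3}{q^2}\right)<\frac{1487}{400}\cdot\frac du<\frac{4d}{u}\le\frac{N}{2q}.
$$
Also $14m^4g\le7u^4d^2\le4dq/u\le N/2$ by (\ref{eqn-u11}).

All the hypotheses of Lemma \ref{lem-genus} now hold. It gives $g\le9md^2/(2a)\le9g/10$, which is absurd because $g>0$.
\end{proof}

For $q^{9/20}\ll d\ll q^{2/3}$, Theorem \ref{thm-curves} is stronger than both $q+1+(d-1)(d-2)\sqrt q$ and the linear bound $dq$. At $d\approx\sqrt q$, for instance, it replaces $q^{3/2}$ by $O(q^{3/2-1/26})$. The following known curve \cite{HV90} shows that the range cannot be extended in general.

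\begin{example}\label{exam-fermat}
Let $q=Q^3$ and $d=Q^2+Q+1$. The Fermat curve $X^d+Y^d+Z^d=0$ is nonsingular. The map $z\mapsto z^d$ is the norm from $\gf(q)$ to $\gf(Q)$, so the number of rational points is
$$
(Q-2)d^2+3d=d(q-d+2)\sim dq .
$$
Here $d\sim q^{2/3}$.
\end{example}

Both applications use the theorem in the following form.

\begin{corollary}\label{cor-curves}
Let $q\ge10^{12}$ be a nonsquare. An irreducible plane curve over the algebraic closure of $\gf(q)$, of degree $d\le2\cdot10^{-8}q^{2/3}$, contains at most $\max\{1.1q,\ 0.41dq\}$ points of $\PG(2,q)$.
\end{corollary}

\begin{proof}
The case $d=1$ is clear. Note that $d^2\le0.01dq$. If the curve is not defined over $\gf(q)$, its points in $\PG(2,q)$ also lie on a conjugate curve, so there are at most $d^2$ of them.

Suppose that the curve is defined over $\gf(q)$. If $d\le25$, then (\ref{eqn-basic}) bounds the number of points by $q+1+625\sqrt q+313\le1.1q$. If $d>25$, then $10q\le0.4dq$ and $16(d^3/q^2)^{1/13}\le0.4$. So Theorem \ref{thm-curves} gives $N\le0.4dq$, and there are at most $d^2/2$ further points.
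\end{proof}

\section{Large arcs in $\PG(2,q)$}\label{sec-arcs}

Let $\cK$ be a $k$-arc, and put $t=q+2-k$. A \emph{tangent} of $\cK$ is a line meeting it in exactly one point. Each point of $\cK$ lies on exactly $t$ tangents. For a point $P$, let $P^*$ be the corresponding line of the dual plane. Put $\mu=1$ if $q$ is even, and $\mu=2$ if $q$ is odd. The link with curves is Segre's theorem on the envelope of the tangents.

\begin{theorem}\cite{Segre67,BL19}\label{thm-Segre}
Suppose that $t\ge1$ and $k\ge\mu t+2$. There is a curve $\Gamma$ of degree $\mu t$ in the dual plane with the following property. For each $P\in\cK$, the line $P^*$ meets $\Gamma$ exactly in the $t$ tangents through $P$, each with multiplicity $\mu$.
\end{theorem}

The second main theorem follows from this and Corollary \ref{cor-curves}, along the lines of Segre's original argument.

\begin{theorem}\label{thm-arcs}
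Let $q$ be a nonsquare. Every arc in $\PG(2,q)$ with at least $q+2-10^{-8}q^{2/3}$ points is contained in a conic if $q$ is odd, and in a hyperoval if $q$ is even.
\end{theorem}

\begin{proof}
We may assume that the arc $\cK$ is complete. If $t=0$, then $q$ is even and $\cK$ is a hyperoval. So let $1\le t\le10^{-8}q^{2/3}$. Then $q\ge10^{12}$ and $k\ge0.99q$.

Let $\cX$ be an irreducible component of $\Gamma$ over the algebraic closure, and let $d\le2t$ be its degree. For $P\in\cK$, the line $P^*$ meets $\cX$ only in rational points, each with multiplicity at most $\mu$. It therefore meets $\cX$ in at least $d/\mu$ points. Different points $P$ give disjoint sets, since a tangent contains only one point of $\cK$. Thus $\cX$ has at least $0.99dq/\mu$ rational points. This exceeds $0.41dq$, so Corollary \ref{cor-curves} gives $0.99d/\mu\le1.1$. Hence $d\le\mu$. Moreover $\cX$ is defined over $\gf(q)$, as it has more than $d^2$ rational points.

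\subsubsection*{The case $d=1$}
Here $\cX=R^*$ for a point $R\notin\cK$. Every line joining $R$ to a point of $\cK$ is a tangent. So $\cK\cup\{R\}$ is an arc, contrary to completeness.

\subsubsection*{The case $d=2$}
Here $q$ is odd and $\cX$ is a conic. The points $P$ for which $P^*$ touches $\cX$ form a conic $\cO$. Each point of $\cK\setminus\cO$ accounts for two of the $q+1$ rational points of $\cX$, so $k+|\cK\setminus\cO|\le q+1$. It follows that $|\cK\setminus\cO|\le t-1$ and $|\cO\setminus\cK|\le2t-2$.

A point outside $\cO$ lies on at least $(q-1)/2>2t$ secants of $\cO$, and one of these meets $\cO$ in two points of $\cK$. Such a point cannot belong to $\cK$. Hence $\cK\subseteq\cO$.
\end{proof}

For $h\in\{1,3\}$, the bounds of \cite{Voloch90,Voloch91} are at least as strong as Theorem \ref{thm-arcs}. For odd $h\ge5$, the deficiency $q^{2/3}$ exceeds $\sqrt{pq}$ by the factor $p^{(h-3)/6}$.

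\section{Codewords of small weight in the code of the plane}\label{sec-code}

We first record an orthogonality relation. A form $f$ of degree $q-1$ has a well-defined value at each point of $\PG(2,q)$. For a binary form of this degree, $\sum_{z\in\gf(q)}f(z,1)=-f(1,0)$. So $f$ sums to zero on every line, and
\begin{equation}\label{eqn-orth}
\sum_Pc_Pf(P)=0\qquad\mbox{for all }\bc=(c_P)\in\C(q).
\end{equation}
In particular, no form of degree $q-1$ vanishes at all but exactly one point of the support of a codeword.

Small sets with this Cayley--Bacharach property are known to lie on curves of low degree; see \cite{EGH96} for this circle of ideas. We shall use the standard fact that the intersection points of two coprime plane curves of degrees $d$ and $r$ impose independent conditions on forms of every degree at least $d+r-2$.

\begin{lemma}\label{lem-cover}
Let $q$ be a nonsquare, and let $S$ be the support of a nonzero codeword of $\C(q)$ with $|S|\le10^{-8}q^{5/3}$. Then $S$ is covered by $n$ lines, each containing at least $0.98q$ points of $S$, where $n\le2|S|/q$ and $\binom{n+1}{2}\le|S|$.
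\end{lemma}

\begin{proof}
All forms in this proof are over the algebraic closure. If $|S|\le q$, a product of $q-1$ linear forms contradicts (\ref{eqn-orth}). So $|S|>q$, and hence $q\ge10^{12}$.

Let $\Phi$ be a nonzero form of least degree $n$ vanishing on $S$. Then $\binom{n+1}{2}\le|S|$, so $n\le q/100$. By minimality, $\Phi$ is a product of distinct irreducible forms $\Phi_i$. Let $d_i=\deg\Phi_i$, and let $S_i$ be the set of points of $S$ at which $\Phi_i$ is the only vanishing factor. Again by minimality, $S_i$ is nonempty.

Put $r=q-1-n$. Suppose that a form of degree $r$, not divisible by $\Phi_i$, vanishes on $S_i$. By the fact above, some form of degree $d_i+r$ vanishes at all but exactly one point of $S_i$. Its product with $\Phi/\Phi_i$ has degree $q-1$ and contradicts (\ref{eqn-orth}).

So the forms of degree $r$, taken modulo $\Phi_i$, are determined by their values on $S_i$. Consequently
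$$
|S_i|\ge\binom{r+2}{2}-\binom{r-d_i+2}{2}\ge d_i\left(r-\frac{d_i}{2}\right)\ge0.98\,d_iq .
$$
The sets $S_i$ are disjoint, so $n\le2|S|/q\le2\cdot10^{-8}q^{2/3}$. Corollary \ref{cor-curves} now forces $d_i=1$ for every $i$.
\end{proof}

This leads to the last main theorem.

\begin{theorem}\label{thm-code}
Let $q=p^h$ with $h\ge3$ odd. Every codeword of $\C(q)$ of weight $w\le10^{-8}q^{5/3}$ is a linear combination of at most $2w/q$ lines.
\end{theorem}

\begin{proof}
Let $\bc$ be such a codeword, assumed nonzero, and let $\ell_1,\ldots,\ell_n$ be the lines given by Lemma \ref{lem-cover}. Fix coordinates for the points, and let $\Psi_i$ be the product of the equations of the lines $\ell_j$ with $j\ne i$.

By (\ref{eqn-orth}), the vector $(c_P\Psi_i(P))_{P\in\ell_i}$ is orthogonal to all forms of degree $q-n$ on $\ell_i$. These forms give an extended Reed--Solomon code, whose dual is given by the forms of degree $n-1$. So there is a form $B$ of degree $n-1$ with $c_P\Psi_i(P)=B(P)$ on $\ell_i$.

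Some value $\gamma_i\in\gf(p)$ is taken by $\bc$ at more than $q/p$ points of $\ell_i$. As $h\ge3$, we have $q/p\ge q^{2/3}>n$. Hence $B=\gamma_i\Psi_i$ on $\ell_i$. Thus $c_P=\gamma_i$ at every point of $\ell_i$ that lies on no other $\ell_j$.

The codeword $\bc'=\bc-\sum_i\gamma_i\bone_{\ell_i}$ is therefore supported on the pairwise intersections of the lines. Its weight is at most $\binom n2\le w$, and no line contains more than $n<0.98q$ points of its support. By Lemma \ref{lem-cover}, $\bc'=0$.
\end{proof}

A digit computation in the manner of \cite{TWD21} shows that the exponent $5/3$ is optimal for cubes.

\begin{example}
Let $q=Q^3$ and $d=Q^2+Q+1$, and let $\bc$ be the incidence vector of the Fermat curve of Example \ref{exam-fermat}. Then
$$
\bc=\bone-(X^d+Y^d+Z^d)^{Q-1}
=\bone-\sum_{i+j+k=Q-1}\binom{Q-1}{i,j,k}X^{id}Y^{jd}Z^{kd}.
$$
The all-one vector $\bone$ is the sum of all lines. So $\C(q)$ contains the $(q-1)$-th power of every linear form over $\gf(q)$. The $\gf(q)$-span of these powers contains each monomial of degree $q-1$ whose multinomial coefficient is nonzero modulo $p$.

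The base-$Q$ digits of $id$ are $(i,i,i)$, so Lucas' theorem gives
$$
\binom{q-1}{id,jd,kd}\equiv\binom{Q-1}{i,j,k}^3\pmod p .
$$
Hence $\bc$ lies in the $\gf(q)$-span of $\C(q)$. Its entries are in $\gf(p)$, so $\bc\in\C(q)$.

The weight of $\bc$ is $d(q-d+2)\sim q^{5/3}$. A nonzero combination of $n$ lines has at least $q+2-n$ collinear points in its support, while the curve has at most $d$ collinear points. So $\bc$ is not a combination of fewer than $q+2-d$ lines.
\end{example}

\section{Concluding remarks}

For nonsquare $q$, this paper has established the following.
\begin{itemize}
\item An absolutely irreducible plane curve of large degree $d$ can have a positive proportion of $dq$ rational points only if $d$ is at least of order $q^{2/3}$ (Theorem \ref{thm-curves}). This is attained when $q$ is a cube.
\item The second largest complete arc satisfies $m'(2,q)<q+2-10^{-8}q^{2/3}$ (Theorem \ref{thm-arcs}).
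\item If $q$ is not prime, codewords of $\C(q)$ of weight up to $10^{-8}q^{5/3}$ are combinations of few lines (Theorem \ref{thm-code}). The exponent is optimal when $q$ is a cube.
\end{itemize}

The constants have not been optimised, and the improvements on the earlier bounds take effect only for very large $q$. The exact value of $m'(2,q)$ remains open, and we do not claim that $2/3$ is the right exponent for arcs.

If $\ell$ is the least prime factor of $h$, Fermat curves show that the threshold for curves is at most of order $q^{1-1/\ell}$. Whether this is the true threshold for $\ell\ge5$ is not decided here. Analogues of Lemma \ref{lem-twisted} for codes with more than two digits would be a natural tool for that question.

\end{document}
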